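# Near-Ramanujan Group-Based Lifts of Unbounded Order

Claude

*Autonomous unpublished manuscript*

## Abstract

A $\Gamma$-lift of a graph $G$ is a cover on which the finite group $\Gamma$ acts freely with quotient $G$. Agarwal, Chandrasekaran, Kolla and Madan proved that abelian lifts of an $n$-vertex graph stop expanding once $|\Gamma|$ is exponential in $n$, and asked how large the group of an expanding lift can be. We show that, in every fixed degree, nearly optimal expansion places no limit on the order of the group. We prove the following.

1. Let $G$ be a $d$-regular $n$-vertex graph with second eigenvalue at most $\lambda$, where $\lambda\ge 2\sqrt{d-1}$. As $p\to\infty$ with $G$ fixed, the new eigenvalues of a random $\mathrm{PSL}_2(\mathbb F_p)$-lift are at most $\lambda+O_d(1/\log n)$ in magnitude.
2. For every $d\ge3$ and $\epsilon>0$, a single $d$-regular graph has a $\Gamma$-lift with nontrivial eigenvalues at most $2\sqrt{d-1}+\epsilon$ in magnitude, for every large simple group $\Gamma$ of Lie type and bounded rank. Thus every degree has near-Ramanujan graphs with boundedly many vertex orbits.
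3. For every $\epsilon>0$, some closed hyperbolic surface has an infinite tower of Galois covers, all with spectral gap at least $1/4-\epsilon$.

## 1 Introduction

For a $d$-regular graph $H$, let $\lambda(H)$ be the largest magnitude of an eigenvalue after one copy of $d$ is removed. The Alon–Boppana bound gives $\lambda(H)\ge 2\sqrt{d-1}-o(1)$ as $H$ grows. The first graphs to meet this bound were arithmetic Cayley graphs [LPS88, Mar88, Mor94], for which $d-1$ must be a prime power.

Other degrees were reached by giving up symmetry. Random regular graphs satisfy $\lambda(H)\le2\sqrt{d-1}+\epsilon$ [Fri08], and so do the new eigenvalues of random permutation lifts [BC19]. The lifting approach of Bilu and Linial [BL06] led to bipartite Ramanujan graphs of all degrees [MSS15, HPS18]. Non-bipartite ones exist as well [HMY24], and a recent preprint constructs them deterministically [OAI26]. These methods do not provide a large group of automorphisms.

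Agarwal, Chandrasekaran, Kolla and Madan [ACKM19] proposed to take one lift of a fixed base graph by a large group. They proved that random cyclic lifts of an $n$-vertex Ramanujan graph have new eigenvalues $O(\sqrt d)$ up to order $2^{\Omega(n/d^2)}$. They also proved that abelian lifts fail beyond order $2^{O(nd)}$. Jeronimo, Mittal, O'Donnell, Paredes and Tulsiani [JMOPT22] reached $2\sqrt{d-1}+\epsilon$ for abelian groups of order up to $\exp(n^{\delta})$, with $\delta=\delta(d,\epsilon)$. In both works the base must grow with the group.

For non-abelian groups, most work concerns Cayley graphs, which are the lifts of a one-vertex graph. Random Cayley graphs of bounded degree are expanders for $\mathrm{SL}_2(\mathbb F_p)$ [BG08], for simple groups of Lie type and bounded rank [BGGT15], and for quasirandom groups [Sab26]. These results do not give a nearly optimal gap. The bound $(2+o(1))\sqrt d$ is known as $d\to\infty$ for unions of arithmetic graphs [Alo21], and for random generators of simple groups when $d\gg\log^4|\Gamma|$ [BvH24]. In fixed degree, Rivin and Sardari [RS19] bound the density of large eigenvalues for $\mathrm{SL}_2(\mathbb F_p)$ and give numerical evidence for an optimal gap.

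### 1.1 Our Results

**Definition ($\Gamma$-lift).** A *signing* of $G=(V,E)$ in a group $\Gamma$ assigns to each oriented edge $e$ an element $s(e)$, with $s(\bar e)=s(e)^{-1}$ on the reversed edge. The corresponding lift has vertex set $V\times\Gamma$. For each edge $e$ from $u$ to $v$, it joins $(u,x)$ to $(v,xs(e))$. In a *random* lift, the edges receive independent uniform elements.

The lift inherits the eigenvalues of $G$. We write $\lambda_{new}$ for the largest magnitude of the remaining ones.

**Theorem 1.** *For all $d\ge3$ and $m\ge2$ there is a constant $C$ with the following property. Let $G$ be a connected $d$-regular graph on $n\ge2$ vertices whose second largest eigenvalue is at most $\lambda$, where $\lambda\ge2\sqrt{d-1}$. With probability tending to $1$ as the prime $p\to\infty$, a random $\mathrm{PSL}_m(\mathbb F_p)$-lift of $G$ satisfies*
$$\lambda_{new}\le\lambda+\frac{C}{\log n}.$$

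If the base has large girth, we need no assumption on its spectrum and can allow more groups.

**Theorem 2.** *For all $d\ge3$, $m\ge1$ and $\epsilon>0$ there is $g$ with the following property. Let $G$ be a connected $d$-regular graph of girth at least $g$, and let $\Gamma$ range over the finite simple groups of Lie type and rank at most $m$. With probability tending to $1$ as $|\Gamma|\to\infty$, a random $\Gamma$-lift of $G$ satisfies*
$$\lambda_{new}\le2\sqrt{d-1}+\epsilon .$$

**Corollary 3.** *For all $d\ge3$, $m\ge1$ and $\epsilon>0$ there is a $d$-regular graph $G$ such that:*

1. *Every sufficiently large finite simple group $\Gamma$ of Lie type and rank at most $m$ gives a $\Gamma$-lift $H$ of $G$ with $\lambda(H)\le2\sqrt{d-1}+\epsilon$.*
2. *There is an infinite tower of proper covers $G\leftarrow H_1\leftarrow H_2\leftarrow\cdots$ in which each $H_i$ is a group-based lift of $G$ and $\lambda(H_i)\le2\sqrt{d-1}+\epsilon$.*

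**Remark 1.** To our knowledge, a fixed base with infinitely many such lifts was known for arbitrarily small $\epsilon$ only when $d-1$ is a prime power.

**Remark 2.** Corollary 3 carries out the one-step construction proposed in [ACKM19], up to $\epsilon$. The base has constant size, so exhaustive search over its $|\Gamma|^{|E|}$ signings takes polynomial time. For $\mathrm{PSL}_2(\mathbb F_p)$, the output is described by a constant number of $2\times2$ matrices, and a neighbor is computed by one matrix multiplication.

The method applies to all operators of finite range. For a group $\Lambda$ and $z\in\mathbb C[\Lambda]$, let $\|z\|_{\rm reg}$ be the norm of $z$ on $\ell^2(\Lambda)$. For a subgroup $\Lambda'$ of finite index, let $\|z\|_{\Lambda'}$ be its norm on the mean-zero functions on the cosets of $\Lambda'$.

**Theorem 4.** *Let $\Lambda$ be a free group of finite rank at least two, or the fundamental group of a closed orientable hyperbolic surface. Let $Z\subset\mathbb C[\Lambda]$ be finite and let $\epsilon>0$. There are finite-index subgroups $\Lambda_0\supsetneq\Lambda_1\supsetneq\cdots$ of $\Lambda$, all normal in $\Lambda_0$, such that*
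$$\|z\|_{\Lambda_i}\le\|z\|_{\rm reg}+\epsilon\qquad\text{for all } z\in Z\text{ and } i\ge0 .$$

**Theorem 5.** *Let $X$ be a closed orientable hyperbolic surface and let $\epsilon>0$. There is a finite cover $X_0\to X$ with an infinite tower of finite Galois covers $X_0\leftarrow X_1\leftarrow\cdots$ such that every $X_i$ has the same Laplace spectrum as $X$ below $1/4-\epsilon$.*

**Remark 3.** If $X$ has spectral gap at least $1/4$, as the Bolza surface does, the whole tower has gap at least $1/4-\epsilon$. Selberg's conjecture predicts $1/4$ for congruence towers, where the Kim–Sarnak bound is $975/4096$ [KS03]. Hide and Magee [HM23] first obtained large closed surfaces with gap $1/4-\epsilon$, without the Galois property. We do not claim that our covers are congruence covers.

**Remark 4.** Our base graph depends on $\epsilon$ and on the rank. We therefore do not settle whether random Cayley graphs of fixed degree have an optimal gap (see [vH25]). We also do not treat alternating groups or unbounded rank.

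**Organization.** Section 2 collects the tools that we quote. Section 3 sets up operators on lifts. Section 4 proves the main technical theorem from a comparison inequality, which is proved in Section 5. Sections 6 and 7 deduce the results above.

## 2 Preliminaries

**Notations.** Base graphs are finite, connected and $d$-regular with $d\ge3$. Multiple edges and loops are allowed, and a loop has two orientations. A path is *reduced* if it never follows an edge by its reverse. Paths of length zero are included. A path $w$ has origin $o(w)$, terminus $t(w)$ and reverse $\bar w$, and $s(w)$ is the product of a signing along $w$.

We write $k=|\Gamma|$. From now on, $O(\cdot)$, $o(1)$ and "w.h.p." refer to $k\to\infty$ with all other data fixed, including $G$.

### 2.1 Spectral Basics

Let $L(F)$ be the von Neumann algebra generated by the regular representation of a free group $F$. Its trace $\tau$ satisfies $\tau(1)=1$ and vanishes on the other group elements. We work in tensor products of $L(F)$ with matrix $*$-algebras. There $\operatorname{Tr}$ denotes the product of $\tau$ with the ordinary matrix trace, and $\|X\|_2^2=\operatorname{Tr}X^*X$.

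For self-adjoint $X$, put
$$N(X,t)=\operatorname{Tr}\mathbf 1_{(t,\infty)}(X).$$
For a matrix this is the number of eigenvalues above $t$. The usual consequences of the min-max principle remain valid [FK86].

**Fact 6.** *For self-adjoint $X,X'$ and arbitrary $T$:*

1. *If $X\le X'$, then $N(X,t)\le N(X',t)$.*
2. *$N(X+X',t+t')\le N(X,t)+N(X',t')$.*
3. *$N(T^*T,t)=N(TT^*,t)$ for $t\ge0$.*
4. *$N(T^*XT,0)\le N(X,0)$, with equality if $T$ is invertible.*
5. *$N(X,t)\le\|X\|_2^2/t^2$ for $t>0$.*

### 2.2 Groups of Lie Type

Let $0<\alpha\le1$. A family of finite groups is *$\alpha$-admissible* if the following hold for each fixed $r$ and all large $k$.

- **(G1)** $|\chi(x)|\le k^{-\alpha}\chi(1)$ for every nontrivial irreducible character $\chi$ and every $x\ne1$.
- **(G2)** Every nonempty reduced word in $r$ letters of length at most $\ln k$, evaluated at independent uniform elements, equals $1$ with probability at most $k^{-\alpha}$.

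**Fact 7.** *The finite simple groups of Lie type and rank at most $m$ are $\alpha$-admissible for some $\alpha=\alpha(m)>0$.*

Indeed, Gluck [Glu93] proved $|\chi(x)|=O(q^{-1/2})\chi(1)$, where $q$ is the size of the field. Gamburd, Hoory, Shahshahani, Shalev and Virág [GHSSV09, Section 4] bound the probability for a word of length $l$ by $O(l^{a}q^{-a'})$, where $a,a'>0$ depend only on the rank. Finally, $k$ is at most a power of $q$ depending only on the rank.

**Fact 8** ([BGGT12, Theorem 1.1]). *For every $r\ge2$, the group $\mathrm{SL}_m(\mathbb C)$ contains a free subgroup of rank $r$ in which any two non-commuting elements generate a Zariski-dense subgroup of $\mathrm{SL}_m(\mathbb C)$.*

## 3 Lifts

### 3.1 Operators on Lifts via Representation Theory

A *unitary signing* $U$ is a signing by unitary operators. For a finitely supported function $\kappa$ on the reduced paths of $G$, put
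$$A_\kappa(U)=\sum_w\kappa(w)\,E_{o(w),t(w)}\otimes U(w),$$
where $E_{u,v}$ is a matrix unit. The same function defines an operator $\widetilde A_\kappa$ on $\ell^2$ of the universal covering tree. Its $(x,y)$ entry is $\kappa$ of the projection of the geodesic from $x$ to $y$. Let $\rho(\kappa)=\|\widetilde A_\kappa\|$.

Reducing a path does not change $U(w)$. Hence
$$A_\kappa(U)^b=\sum_w\kappa^{*b}(w)\,E_{o(w),t(w)}\otimes U(w),\tag{1}$$
where the coefficients $\kappa^{*b}(w)$ are the entries of $\widetilde A_\kappa^{\,b}$. In particular they do not depend on $U$.

We call $\kappa$ a *kernel of range $\ell\ge1$* if it is supported on paths of length at most $\ell$, satisfies $\kappa(\bar w)=\overline{\kappa(w)}$, and has $\sum_{o(w)=v}|\kappa(w)|\le1$ for every $v$. Then $A_\kappa(U)$ is self-adjoint, and its norm is at most $1$ by the Schur test. The *adjacency kernel* has value $1/d$ on each oriented edge, and $\rho=2\sqrt{d-1}/d$.

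Let $\pi$ be the regular representation of $\Gamma$ restricted to mean-zero functions. Splitting off the functions that are constant on fibers shows that, for the adjacency kernel,
$$\lambda_{new}=d\,\|A_\kappa(\pi\circ s)\| .$$

On a forest, a unitary signing can be removed by a block-diagonal unitary conjugation: at each vertex, use the product of the signing along the path from a root. We use this observation twice.

### 3.2 Light Sets of Edges

Fix a kernel $\kappa$ of range $\ell$ and write $A(U)=A_\kappa(U)$. The distance to a set of edges means the distance to the nearest endpoint.

**Definition 9.** Let $0\le\lambda\le1$. A set $S\subseteq E$ is *$(\lambda,\delta)$-light* if there is a function $\varphi:V\to[0,1]$, vanishing within distance $\ell$ of $S$, such that for every unitary signing $U$,
$$A(U)\le B(U)+\delta,\qquad\text{where}\quad B(U)=\varphi A(U)\varphi+\lambda(1-\varphi^2).$$

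The operator $B(U)$ has norm at most $1$ and does not depend on the values of $U$ on $S$. For $t\ge\lambda$ we have $B(U)-t\le\varphi(A(U)-t)\varphi$. Fact 6 therefore gives
$$N(B(U),t)\le N(A(U),t)\qquad(t\ge\lambda).\tag{2}$$

The next lemma is a form of IMS localization [CFKS87].

**Lemma 10.** *Let $W$ be the set of vertices within distance $\ell+R$ of $S$. Suppose that, for every $U$, the compression of $A(U)$ to $W$ has norm at most $\lambda$. Then $S$ is $(\lambda,2\ell^2/R^2)$-light, for both $\kappa$ and $-\kappa$.*

*Proof.* Put
$$\vartheta(v)=\frac{\pi}{2}\min\Bigl(1,\frac{\max(0,\operatorname{dist}(v,S)-\ell)}{R}\Bigr),\qquad\varphi=\sin\vartheta,\qquad\psi=\cos\vartheta .$$
The operator $A-\varphi A\varphi-\psi A\psi$ has coefficients $\kappa(w)\bigl(1-\cos(\vartheta(o(w))-\vartheta(t(w)))\bigr)$. The second factor lies in $[0,2\ell^2/R^2]$, so this operator has norm at most $2\ell^2/R^2$. Since $\psi$ is supported in $W$, we have $\psi A\psi\le\lambda\psi^2$. The same argument applies to $-A$. ∎

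## 4 Expansion of Random $\Gamma$-lifts

Let $s$ be a random signing in a group from an $\alpha$-admissible family. Call a path $w$ *$S$-mixing* if w.h.p. the restriction of $s$ to $E\setminus S$ satisfies
$$\bigl\|\mathbb E\bigl[\sigma(s(w))\bigm| s|_{E\setminus S}\bigr]\bigr\|\le k^{-\alpha}\quad\text{for all nontrivial irreducible unitary representations }\sigma.\tag{3}$$

**Theorem 11.** *There are constants $C=C(d,\ell,\alpha,\lambda_0)$ and $J=J(\ell,\delta,K)$ with the following property. Let $\kappa$ be a kernel of range $\ell$ on $G$. Let $0<\delta<1$, $\lambda_0>0$ and $\max(\lambda_0,\rho(\kappa))\le\lambda\le1$. Suppose that $E$ is partitioned into sets $S_1,\dots,S_K$ such that:*

- *(I) each $S_i$ is $(\lambda,\delta)$-light;*
- *(II) each reduced path of length at most $J$ that uses an edge of $S_i$ is $S_i$-mixing.*

*Then, for every fixed finite-dimensional unitary signing $Y$, w.h.p.*
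$$A_\kappa\bigl((\pi\circ s)\otimes Y\bigr)\le\lambda+C\sqrt\delta .$$

We first describe the argument. We tensor every edge with a free generator, which removes all spectrum above $\lambda$. We then delete these generators, one set $S_i$ at a time. A step raises the top of the spectrum by at most $\delta$, but the total $K\delta$ is too large to be useful.

We show that only a $k^{-\Omega(1)}$ fraction of the spectrum above $\lambda+\sqrt\delta$ rises appreciably in a step. The exponent does not depend on $K$. An eigenvalue that ends far above $\lambda$ must rise many times, and the fractions multiply. Since the total trace is $O(k)$, no such eigenvalue remains.

Interpolation with a free model appears in [CGP22, BBvH23], and the stepwise replacement is in the style of Lindeberg. Bounding the density of large eigenvalues through girth goes back to Sarnak and Xue [SX91]. The additional ingredient is the following inequality, whose error term involves only the part of the spectrum that is already large.

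**Lemma 12.** *For every $\eta\in(0,1)$ there are $J_0$ and $C_0$ with the following property. Let $A,A',B$ be self-adjoint of norm at most $1$, with $A,A'\le B+\delta$ for some $\delta\ge\eta$. Let $t\ge0$ and $P=\mathbf 1_{(t,\infty)}(B)$. Then*
$$N(A',t+2\delta+\eta)\le N(A,t+2\delta)+C_0\sum_{b=1}^{J_0}\bigl\|P(A'^{\,b}-A^b)P\bigr\|_2^2 .$$

We prove the lemma in Section 5.

*Proof of Theorem 11.* Put $\epsilon=\sqrt\delta$ and $\eta=\delta/K$. Take $J_0,C_0$ from Lemma 12 and let $J=\ell J_0$.

Let $F$ be free with one generator for each edge of $G$. Let $z$ be the corresponding signing by unitaries in $L(F)$. For $0\le i\le K$, define $A_i=A(U_i)$, where
$$U_i(e)=\begin{cases}\pi(s(e))\otimes Y(e)\otimes1,&e\in S_1\cup\dots\cup S_i,\\ \pi(s(e))\otimes Y(e)\otimes z(e),&\text{otherwise.}\end{cases}$$
After reordering the factors, these operators lie in
$$\mathcal M=\pi(\mathbb C[\Gamma])\otimes\mathcal A,\qquad\mathcal A=M_n\otimes M_{\dim Y}\otimes L(F).$$
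We have $\operatorname{Tr}1=O(k)$.

The lift of $G$ defined by $z$ is a forest of copies of the universal cover, so $\|A_0\|=\rho(\kappa)\le\lambda$. At the other end, $A_K$ is the matrix in the theorem tensored with $1\in L(F)$. Hence $N(A_K,t)$ is an integer.

The signings $U_{i-1}$ and $U_i$ agree outside $S_i$. They therefore give the same operator $B_i$ in Definition 9, and
$$A_{i-1},A_i\le B_i+\delta .$$
The operator $B_i$ depends only on $s|_{E\setminus S_i}$.

Set
$$c=\frac{\alpha}{2\ell\ln d+2\ln(2/\lambda_0)},\qquad\beta=\frac c5,$$
and let $L$ be the largest even integer not exceeding $c\ln k$. Then $\ell L\le\ln k$, and both $d^{\ell L}$ and $(2/\lambda_0)^L$ are at most $k^{\alpha/2}$.

Call $s|_{E\setminus S_i}$ *good* if:

- (a) $s(w)\ne1$ for every reduced path $w$ that avoids $S_i$ and has length between $1$ and $\ell L$;
- (b) inequality (3), with $S=S_i$, holds for every path in (II).

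There are at most $2nd^{\ell L}$ paths in (a), and each spells a nonempty reduced word in the edges. By (G2), condition (a) fails with probability $O(k^{-\alpha/2})$. Condition (b) concerns $O(1)$ paths. So w.h.p. all $K$ restrictions are good.

For $X\in\mathcal M$, let $\Phi(X)$ be the average of $\pi(h)X\pi(h)^*$ over $h\in\Gamma$. This is a positive map. In the next two claims, fix a good restriction $s|_{E\setminus S_i}$ and a number $t\ge\lambda+\epsilon$, and let $P=\mathbf 1_{(t,\infty)}(B_i)$.

**Claim 13.** *For large $k$, we have $\|\Phi(P)\|+k^{-\alpha}\le k^{-2\beta\epsilon}$.*

*Proof.* Write $B_i=A_{\kappa'}(U_i)$. The function $\kappa'$ is supported on paths of length at most $\ell$ that avoid $S_i$, and its absolute sum over paths from any vertex is at most $2$. On the tree,
$$\widetilde A_{\kappa'}=\varphi\widetilde A_\kappa\varphi+\lambda(1-\varphi^2),$$
which has norm at most $\lambda$.

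Expand $B_i^L$ by (1). The paths of length zero contribute a diagonal operator of norm at most $\lambda^L$. Every other path has $s(w)\ne1$, by (a). On an irreducible component with character $\chi$, the conjugation average of $\pi(s(w))$ is the scalar $\chi(s(w))/\chi(1)$. Thus (G1) gives
$$\|\Phi(B_i^L)\|\le\lambda^L+n2^Lk^{-\alpha}.$$
Since $0\le P\le(\lambda+\epsilon)^{-L}B_i^L$ and $\lambda_0\le\lambda\le1$,
$$\|\Phi(P)\|\le(1+\epsilon)^{-L}+nk^{-\alpha/2}=O(k^{-c\epsilon/2}).$$
The claim follows because $2\beta<c/2\le\alpha/2$. ∎

**Claim 14.** *Taking the expectation over $s|_{S_i}$,*
$$\mathbb E\sum_{b=1}^{J_0}\bigl\|P(A_i^b-A_{i-1}^b)P\bigr\|_2^2\le O(k^{-2\beta\epsilon})\operatorname{Tr}P .$$

*Proof.* In (1), a reduced path that avoids $S_i$ contributes equally to $A_i^b$ and $A_{i-1}^b$. Their difference is therefore a sum of $O(1)$ terms $\pi(s(w))\otimes T$. Here $w$ is a path as in (II), and $T\in\mathcal A$ is a contraction that does not depend on $s$. By Cauchy–Schwarz it suffices to bound one such term.

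Put $Q=(1\otimes T)P(1\otimes T)^*$ and $h=s(w)$. Then
$$\|P(\pi(h)\otimes T)P\|_2^2=\operatorname{Tr}\bigl(P\,\pi(h)Q\pi(h)^*\bigr).$$
Neither $P$ nor $Q$ depends on $s|_{S_i}$. Conjugation by $\pi(h)$ is a unitary representation of $\Gamma$ for the norm $\|\cdot\|_2$, and $\Phi$ is the projection onto its invariant vectors. Applying (3) on the orthogonal complement gives
$$\mathbb E\operatorname{Tr}\bigl(P\,\pi(h)Q\pi(h)^*\bigr)\le\operatorname{Tr}(P\,\Phi(Q))+k^{-\alpha}\|P\|_2\|Q\|_2 .$$
Now $\Phi(Q)=(1\otimes T)\Phi(P)(1\otimes T)^*$ and $\|Q\|_2\le\|P\|_2=(\operatorname{Tr}P)^{1/2}$. So the right side is at most $(\|\Phi(P)\|+k^{-\alpha})\operatorname{Tr}P$. Apply Claim 13. ∎

We now combine the steps. Let $M=\lceil2/(\beta\epsilon)\rceil$. For $0\le i\le K$ and $0\le j\le M$, define
$$t_{i,j}=\lambda+\epsilon+2\delta j+\eta i,\qquad x_{i,j}=N(A_i,t_{i,j}).$$
For $i,j\ge1$, apply Lemma 12 with $A=A_{i-1}$, $A'=A_i$, $B=B_i$ and $t=t_{i-1,j-1}$. By (2), we have $\operatorname{Tr}P\le x_{i-1,j-1}$.

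Condition on a good restriction $s|_{E\setminus S_i}$. By Claim 14 and Markov's inequality, the error term in Lemma 12 is at most $k^{-\beta\epsilon}\operatorname{Tr}P$, except with probability $O(k^{-\beta\epsilon})$. There are $KM=O(1)$ pairs $(i,j)$. Hence w.h.p.
$$x_{i,j}\le x_{i-1,j}+k^{-\beta\epsilon}\,x_{i-1,j-1}\qquad(1\le i\le K,\ 1\le j\le M).$$

Since $x_{0,j}=0$, summing over $i$ gives
$$\max_i x_{i,j}\le Kk^{-\beta\epsilon}\max_i x_{i,j-1}.$$
Also $x_{i,0}\le\operatorname{Tr}1=O(k)$. Therefore
$$x_{K,M}\le K^Mk^{-2}\cdot O(k)<1$$
for large $k$. This number is an integer, so it is zero. Consequently
$$A_K\le t_{K,M}=\lambda+\epsilon+2\delta M+\delta\le\lambda+(4+4/\beta)\sqrt\delta .$$
The constant $\beta$ depends only on $d,\ell,\alpha,\lambda_0$. ∎

## 5 Comparison Inequality

The proof uses the Birman–Schwinger principle to count eigenvalues inside the range of $P$.

*Proof of Lemma 12.* Put $u=t+2\delta$. If $u>1$, the left side is zero, so assume $u\le1$.

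Let $X=A-P$ and $X'=A'-P$. Since $B\le1$ and $t\ge0$, we have $B-P\le t$. Hence $-2\le X,X'\le t+\delta$. The spectra of $u-X$ and $u-X'$ thus lie in $[\eta,3]$. Let $R$ and $R'$ be their inverses.

We have $R^{1/2}(A-u)R^{1/2}=R^{1/2}PR^{1/2}-1$. Parts 4 and 3 of Fact 6 give
$$N(A,u)=N(R^{1/2}PR^{1/2},1)=N(PRP,1).\tag{4}$$
For $0<x\le3$ we have $(x+\eta)^{-1}\le(1+\eta/3)^{-1}x^{-1}$. The same argument at $u+\eta$ therefore gives
$$N(A',u+\eta)=N\bigl(P(u+\eta-X')^{-1}P,1\bigr)\le N(PR'P,1+\eta/3).\tag{5}$$

Choose a real polynomial $f$ with $|f(x)-1/x|\le\eta/9$ on $[\eta,3]$, and let $J_0$ be its degree. Put
$$\Delta=P\bigl(f(u-X')-f(u-X)\bigr)P .$$
Then $PR'P\le PRP+\Delta+2\eta/9$. By (4), (5) and Fact 6,
$$N(A',u+\eta)\le N(A,u)+N(\Delta,\eta/9)\le N(A,u)+81\eta^{-2}\|\Delta\|_2^2 .$$

Expanding $Pf(u-A+P)P$ gives a linear combination of $P$ and of products of the contractions $PA^bP$, with $1\le b\le J_0$. The number of terms, their lengths and their coefficients are bounded in terms of $\eta$, uniformly for $u\in[0,1]$. The expansion for $A'$ has the same coefficients.

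Replace the factors in each product one at a time. This bounds $\|\Delta\|_2$ by a constant depending on $\eta$ times $\sum_{b\le J_0}\|P(A'^{\,b}-A^b)P\|_2$. Cauchy–Schwarz completes the proof. ∎

## 6 Proofs of Theorems 1 and 2

### 6.1 Base Graphs of Large Girth

Theorem 2 follows from Fact 7 and the next result, applied to the adjacency kernel with $Y=1$ and error $\epsilon/d$.

**Theorem 15.** *For all $d,\ell,\alpha,\epsilon$ there is $g$ with the following property. Let $G$ have girth at least $g$, let $\kappa$ be a kernel of range $\ell$, and let $Y$ be a fixed finite-dimensional unitary signing. For a random signing $s$ in an $\alpha$-admissible family, w.h.p.*
$$\bigl\|A_\kappa\bigl((\pi\circ s)\otimes Y\bigr)\bigr\|\le\rho(\kappa)+\epsilon .$$

*Proof.* Assume $\epsilon<1$. Put $\lambda_0=\epsilon/2$ and $\lambda=\max(\lambda_0,\rho(\kappa))$, and take $C$ from Theorem 11. Choose an integer $R$ so that $\delta=2\ell^2/R^2$ satisfies $\delta<1$ and $C\sqrt\delta\le\epsilon/2$.

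Color the edges greedily so that distinct edges of the same color are at distance more than $2R+3\ell$. This gives classes $S_1,\dots,S_K$, possibly empty, with $K$ depending only on $d,\ell,R$. Take $J=J(\ell,\delta,K)$ from Theorem 11, and then choose
$$g>\max(J,\,2R+4\ell+2).$$
None of these choices depends on $G$ or $\kappa$.

For (I), let $W_e$ be the set of vertices within distance $\ell+R$ of an edge $e$. The sets $W_e$ with $e\in S_i$ are at mutual distance more than $\ell$. So the compression of $A(U)$ to their union is a direct sum over $e$.

The paths contributing to the summand for $e$ stay within distance $R+2\ell$ of $e$, and this neighborhood is a tree. We remove the signing there. The summand becomes a compression of $\widetilde A_\kappa\otimes1$, so its norm is at most $\rho(\kappa)$. Lemma 10 gives (I).

For (II), a reduced path of length at most $J<g$ repeats no edge. If it uses $S_i$, then $s(w)$ is uniform even after conditioning on $s|_{E\setminus S_i}$. The expectation in (3) is then zero.

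Apply Theorem 11 to $\kappa$ and to $-\kappa$. ∎

### 6.2 Arbitrary Base Graphs

Without a girth assumption, a short path may use an edge many times. The next lemma handles this, using the standard quasirandomness bound (see [Gow08]). It is essential that its exponent does not depend on the word.

**Lemma 16.** *Let $\Gamma=\mathrm{PSL}_m(\mathbb F_p)$ and $D=m^2-1$. Fix a reduced word $w(x,h_1,\dots,h_r)$ in which $x$ or $x^{-1}$ occurs. Then, w.h.p. over uniform $h\in\Gamma^r$,*
$$\|\mathbb E_x\,\sigma(w(x,h))\|\le k^{-1/(5D^2)}$$
*for every nontrivial irreducible unitary representation $\sigma$.*

*Proof.* We may sample in $\mathrm{SL}_m(\mathbb F_p)$ and regard $\sigma$ as a representation of that group. Put
$$v(x,y,h)=w(x,h)w(y,h)^{-1},\qquad\Psi(\mathbf x,\mathbf y,h)=\prod_{j=1}^Dv(x_j,y_j,h).$$

We first show that $\Psi(\cdot,\cdot,h)$ is dominant over $\mathbb C$ for some $h$. The words $v_1=v(x_1,y_1,h)$ and $v_2=v(x_2,y_2,h)$ are nontrivial. If they commuted in the free group, we would have $v_1^a=v_2^{a'}$ with $a,a'\ne0$. Substituting $y_1=x_1$ would give $v_2^{a'}=1$, which is impossible. By Fact 8, there is thus $h\in\mathrm{SL}_m(\mathbb C)^r$ for which the values of $v(\cdot,\cdot,h)$ generate a Zariski-dense subgroup.

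This set of values is symmetric and contains $1$. Let $V_j$ be the Zariski closure of its $j$-fold product set. The varieties $V_j$ are irreducible and increasing. If $V_j=V_{j+1}$, then $V_j$ contains the generated subgroup and so equals $\mathrm{SL}_m(\mathbb C)$. Otherwise the dimension increases. Hence $V_D=\mathrm{SL}_m(\mathbb C)$, which proves dominance.

In characteristic zero, it follows that the differential of $\Psi$ in $(\mathbf x,\mathbf y)$ is surjective somewhere. Write it in the left-invariant frames given by an integral basis of $\mathfrak{sl}_m$. Some $D\times D$ minor $\Theta(\mathbf x,\mathbf y,h)$ is then an integer polynomial that does not vanish identically on $\mathrm{SL}_m^{2D+r}$.

Since $\mathrm{SL}_m(\mathbb Z)$ is Zariski dense, $\Theta$ is nonzero at an integer point. It therefore does not vanish identically modulo any large $p$. A variety of dimension $a$ and bounded degree has $O(p^a)$ points over $\mathbb F_p$, so $\Pr[\Theta=0]=O(1/p)$. By Markov's inequality, w.h.p. $h$ satisfies
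$$\Pr_{\mathbf x,\mathbf y}[\Theta=0]\le p^{-1/2}.$$

Fix such an $h$. In any fiber of $\Psi(\cdot,\cdot,h)$, the points with $\Theta\ne0$ lie on components of codimension $D$ and bounded total degree. So the law of $\Psi$ is $\nu_1+\nu_2$, where $\nu_1$ has atoms $O(p^{-D})$ and $\nu_2$ has mass at most $p^{-1/2}$. Plancherel's identity gives
$$\dim\sigma\cdot\Bigl\|\sum_\gamma\nu_1(\gamma)\sigma(\gamma)\Bigr\|^2\le|\mathrm{SL}_m(\mathbb F_p)|\sum_\gamma\nu_1(\gamma)^2=O(1).$$
The classical bound $\dim\sigma\ge(p-1)/2$ now yields $\|\mathbb E\,\sigma(\Psi)\|=O(p^{-1/2})$, uniformly in $\sigma$.

Finally, $\mathbb E\,\sigma(\Psi)=(TT^*)^D$ for $T=\mathbb E_x\sigma(w(x,h))$. Thus $\|T\|=O(p^{-1/(4D)})$, and the lemma follows from $k\le p^D$. ∎

*Proof of Theorem 1.* By enlarging $C$, we may assume that $R=\lfloor\frac12\log_dn\rfloor$ is at least $2$. Use the adjacency kernel, and let each $S_i$ be a single edge. Choose $\alpha=\alpha(m)\le1/(5D^2)$ as in Fact 7. A reduced path spells a reduced word, so Lemma 16 gives (II) for every fixed $J$.

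For (I), we bound vectors of small support by the spectrum of the base, as in [ACKM19]. The set $W$ in Lemma 10 has at most $2d^{R+2}\le2d^2\sqrt n$ vertices. Let $f$ be a vector-valued function supported in $W$, and let $|f|$ be its pointwise norm. Write $A_G$ for the adjacency matrix. Separating the constant component of $|f|$ gives
$$|\langle f,A(U)f\rangle|\le\frac1d\langle|f|,A_G|f|\rangle\le\Bigl(\frac\lambda d+\frac{|W|}n\Bigr)\|f\|^2 .$$
So every edge is $(\lambda',2/R^2)$-light, where $\lambda'=\min(1,\lambda/d+2d^2/\sqrt n)$.

We have $\lambda'\ge\rho(\kappa)\ge1/\sqrt d$. Apply Theorem 11 to $\pm\kappa$, with $Y=1$ and $\lambda_0=1/\sqrt d$. It gives, w.h.p.,
$$\lambda_{new}\le\lambda+\frac{2d^3}{\sqrt n}+\frac{C'}{R},$$
where $C'$ depends only on $d$ and $m$. ∎

## 7 Towers of Lifts

**Lemma 17.** *Let $G$, $\ell$ and $\epsilon$ be as in Theorem 15, with $\alpha$ admissible for the groups $\mathrm{PSL}_2(\mathbb F_p)$. Fix finitely many kernels of range $\ell$. There is an infinite tower of proper covers $G\leftarrow H_1\leftarrow H_2\leftarrow\cdots$, each a group-based lift of $G$, with the following property. Each of the kernels $\kappa$ has norm at most $\rho(\kappa)+\epsilon$ on the functions on $H_i$ that sum to zero over every fiber of $H_i\to G$.*

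*Proof.* Suppose that $H_i$ is defined by a signing $(s_1,\dots,s_i)$ in $\Gamma_1\times\dots\times\Gamma_i$, starting from $H_0=G$. Let $Y$ be this signing composed with the regular representation. Add a random signing $s_{i+1}$ in $\Gamma_{i+1}=\mathrm{PSL}_2(\mathbb F_p)$.

The operator on the resulting lift is the direct sum of the operator on $H_i$ and $A_\kappa((\pi\circ s_{i+1})\otimes Y)$. The girth required in Theorem 15 does not depend on $Y$. So for large $p$, some choice of $s_{i+1}$ works for all the kernels. ∎

*Proof of Corollary 3.* A large random $d$-regular graph $G$ has $\lambda(G)\le2\sqrt{d-1}+\epsilon$ with probability tending to $1$ [Fri08]. For each fixed $g$, it has girth at least $g$ with probability bounded away from zero [Bol80]. Fix a graph with both properties, and apply Theorem 2 and Lemma 17. ∎

*Proof of Theorem 4.* First let $\Lambda$ be free of rank $r$. Replacing $z$ by $z^*z$, rescaling and decreasing $\epsilon$, we may assume that the elements of $Z$ are self-adjoint with $\ell^1$ norm at most $1$. Add to $Z$ the average $z_0$ of the generators and their inverses, and assume $\|z_0\|_{\rm reg}+\epsilon<1$.

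Consider the Schreier graph of $r$ independent uniform permutations of $n$ points. Bordenave and Collins [BC19] proved that the norm of each $z$ on its mean-zero functions tends to $\|z\|_{\rm reg}$ in probability. Its short cycle counts converge to independent Poisson variables [DJPP13]. So it has girth at least any fixed $g$ with probability bounded away from zero.

Fix such a graph $G$, with girth sufficient for Lemma 17 and with these norms at most $\|z\|_{\rm reg}+\epsilon$ for $z\in Z$. The bound for $z_0$ shows that $G$ is connected.

Each $z\in Z$ defines a kernel, whose value on a path is the coefficient in $z$ of the word read along it. This kernel has $\rho=\|z\|_{\rm reg}$. Every lift of $G$ is again a Schreier graph of $\Lambda$, on which the kernel acts as $z$.

Lemma 17 now gives a tower on whose mean-zero functions every $z\in Z$ has norm at most $\|z\|_{\rm reg}+\epsilon$. The bound for $z_0$ shows that all $H_i$ are connected. Let $\Lambda_i$ be the stabilizers of compatible base vertices. Then $\Lambda_i$ is the kernel of a surjection $\Lambda_0\to\Gamma_1\times\dots\times\Gamma_i$, as required.

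Now let $\Lambda$ be a surface group. Louder and Magee [LM25] proved that it is $C^*$-residually free. That is, for every finite $Z$ and $\epsilon>0$ there is a homomorphism $f$ to a free group with
$$\|f(z)\|_{\rm reg}\le\|z\|_{\rm reg}+\epsilon/2\qquad(z\in Z).$$
Passing to the image does not change these norms, so we may take $f$ surjective. Since $\Lambda$ is non-amenable, we may again include $z_0$ with $\|z_0\|_{\rm reg}+\epsilon<1$. This forces the image to have rank at least two. Apply the free case to $f(Z)$ with error $\epsilon/2$, and take preimages under $f$. ∎

*Proof of Theorem 5.* Let $\Lambda=\pi_1(X)$. We use the following theorem ([LM25]; see [Mag25, Section 3.2]). If finite-index subgroups $\Lambda^{(j)}$ satisfy
$$\|z\|_{\Lambda^{(j)}}\to\|z\|_{\rm reg}\qquad\text{for all }z\in\mathbb C[\Lambda],\tag{6}$$
then the corresponding covers have the same spectrum as $X$ below $1/4-\epsilon$ for all large $j$.

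For (6), it suffices to prove $\limsup_j\|z\|_{\Lambda^{(j)}}\le\|z\|_{\rm reg}$ for all $z$. Indeed, this gives a unital $*$-homomorphism from $C^*_r(\Lambda)$ to each ultraproduct of the matrix algebras. It is isometric because $C_r^*(\Lambda)$ is simple [dlH85].

Choose finite sets $Z_1\subset Z_2\subset\cdots$ exhausting the elements of $\mathbb C[\Lambda]$ with Gaussian rational coefficients. Apply Theorem 4 to $Z_j$ with error $1/j$. This gives a tower for each $j$, whose members are Galois over its first member.

Choosing any one member from each tower gives a sequence satisfying (6). If every tower had a member whose spectrum below $1/4-\epsilon$ differed from that of $X$, those members would contradict the quoted theorem. Hence some tower has no such member. ∎
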